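\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Number}[thm]{\!\!}
\newenvironment{numba}{\begin{Number}\rm}{\end{Number}}
\newenvironment{proof}{{\noindent\bf Proof.}}{\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newcommand{\Punkt}{\nopagebreak\hspace*{\fill}$\Box$}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cg}{{\mathfrak g}}
\newcommand{\ck}{{\mathfrak k}}
\newcommand{\cp}{{\mathfrak p}}
\newcommand{\cq}{{\mathfrak q}}
\newcommand{\cn}{{\mathfrak n}}
\newcommand{\cs}{{\mathfrak s}}
\newcommand{\cz}{{\mathfrak z}}
\newcommand{\ca}{{\mathfrak a}}
\newcommand{\rad}{{\mathfrak r}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cS}{{\cal S}}
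\newcommand{\cL}{{\cal L}}
\newcommand{\cN}{{\cal N}}
\newcommand{\sub}{\subseteq}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\wb}{\overline}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\begin{document}
\begin{center}
{\Large\bf Analytic globalization of $(\cg,\ck)$-modules\\[2mm]
for arbitrary Lie groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Let $G$ be any simply connected Lie group, and let $\ck$ be the fixed algebra
of a Cartan involution of a Levi factor of its Lie algebra~$\cg$.
We show that every finitely generated $(\cg,\ck)$-module is a dense submodule
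of a canonical analytic representation of~$G$, and that this construction
is an exact functor. The group need not be reductive and the module need not
be admissible. For Harish-Chandra modules of semisimple groups we recover
Schmid's minimal globalization. The representations obtained are topological
$C^\infty_c(G)$-modules, although they need not have moderate growth.
The proof rests on a theorem of Ehrenpreis--Malgrange type for invariant
systems of differential equations on a complex crown of~$G$.
\end{abstract}
{\footnotesize {\em Classification}: 22E45 (Primary); 17B35, 22E30, 32M05, 35N10, 46A13.}\\[6mm]
{\bf\large Introduction and statement of results}\\[3mm]
Analytic vectors lead from representations of a Lie group to modules over its
Lie algebra. This article is about the way back.
Let $G$ be a connected, simply connected, finite-dimensional real Lie group with
Lie algebra~$\cg$. Let $U:=U(\cg_\C)$, and let $G_\C$ be the simply connected
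group with Lie algebra~$\cg_\C$.
For a topological $G$-module~$E$ (in the sense of \cite{Glo}),
the space $E^\omega$ consists of the vectors whose orbit map, near~$1$, extends
holomorphically to some identity neighbourhood $V\sub G_\C$. It carries
the locally convex direct limit of the compact-open topologies, as $V$ shrinks.
Following Gimperlein, Kr\"otz and Schlichtkrull \cite[\S3]{GKS}, we call $E$
\emph{analytic} if $E=E^\omega$ as a locally convex space.\\[3mm]
{\bf Results concerning the globalization of modules}\\[3mm]
Fix a Levi decomposition $\cg=\rad\rtimes\cs$ and a Cartan decomposition
$\cs=\ck\oplus\cp$. By a \emph{$(\cg,\ck)$-module} we mean a $U$-module which is a sum
of finite-dimensional simple $\ck$-modules.

If the group is reductive and $M$ is a Harish-Chandra module, then $M$ is dense in an
analytic representation, its minimal globalization, and this depends exactly on~$M$.
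These are theorems of Schmid \cite{Sch} and Kashiwara--Schmid \cite{KSd};
see \cite{GKS} for another approach to the analytic globalization and \cite{GK} for sharp quantitative versions.
Reductivity and finite $\ck$-multiplicities are essential in these works.
The general theory of \cite{GKS} and \cite{Glo} allows any Lie group, but it
starts from a representation of the group. This suggests the following question.\\[3mm]
{\bf Problem.} For arbitrary $G$, does every finitely generated $(\cg,\ck)$-module
come from an analytic representation of~$G$? Can the latter be chosen by an exact functor?\\[3mm]
We answer both parts in the affirmative.
Write $G=R\rtimes S$ and $G_\C=R_\C\rtimes S_\C$. Let $K_\C\sub S_\C$ be the connected
subgroup with Lie algebra~$\ck_\C$, and let $o$ be the base point of $S_\C/K_\C$.
The crown domain of Akhiezer and Gindikin \cite{AG} is
\[
\Xi:=S\exp(i\Omega)o\sub S_\C/K_\C,\qquad
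\Omega:=\{H\in\cp\colon \|\ad_\cs H\|<\pi/2\}.
\]
Put $Y:=R_\C\times\Xi\sub G_\C/K_\C$, and let $G^\sharp$ be the universal covering of the
preimage of $Y$ in~$G_\C$, with a base point~$1$ over the identity.
The group $G$ acts on $G^\sharp$ from the left, and $U$ acts on $\cO(G^\sharp)$ by left invariant
differential operators. For a finitely generated $(\cg,\ck)$-module~$M$, consider
the Fr\'echet space
\[
M^\vee:=\Hom_U(M,\cO(G^\sharp))\quad\mbox{and its strong dual}\quad \wh M:=(M^\vee)'.
\]
Define $\iota\colon M\to\wh M$ by $\iota(m)(\varphi):=\varphi(m)(1)$. Let $G$ act on $\wh M$ by
$(g\mu)(\varphi):=\mu(\varphi^g)$, where $\varphi^g(m)(x):=\varphi(m)(gx)$.\\[3mm]
{\bf Theorem A.} \emph{Let $M$ be a finitely generated $(\cg,\ck)$-module.}
\begin{itemize}
\item[(a)] \emph{$\wh M$ is a nuclear Silva space, an analytic $G$-module and a topological
$C^\infty_c(G)$-module.}
\item[(b)] \emph{$\iota\colon M\to\wh M$ is an injective homomorphism of $U$-modules with dense image.}
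\item[(c)] \emph{If $0\to M_1\to M\to M_2\to0$ is exact, then
$0\to\wh M_1\to\wh M\to\wh M_2\to0$ is topologically exact.}
\item[(d)] \emph{Let $E$ be a complete topological $G$-module and $T\colon M\to E^\omega$ be
$U$-linear. If the orbit maps of all vectors $T(m)$ extend holomorphically to $G^\sharp$,
then $T$ extends uniquely to a continuous linear $G$-map $\wh M\to E$.}
\end{itemize}
The theorem carries over to groups which are not simply connected.\\[3mm]
{\bf Corollary B.} \emph{Let $G_1=G/\Gamma$ be a connected Lie group with universal covering~$G$,
whose Levi subgroups have finite centre. Let $K_1\sub G_1$ be a maximal compact subgroup,
with Lie algebra containing~$\ck$. Then $M\mapsto\wh M$ is an exact, faithful functor from
finitely generated $(\cg,K_1)$-modules to analytic $G_1$-modules, and $M$ is dense in $\wh M$.}\\[3mm]
In the classical case we obtain the known functor.\\[3mm]
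{\bf Proposition C.} \emph{If $G_1$ is semisimple with finite centre and $M$ is a
Harish-Chandra module, then $\wh M$ is the minimal globalization of~$M$.}\\[3mm]
{\bf Remark 1.} One cannot ask for moderate growth in Theorem~A.
Let $G$ be the Heisenberg group, and let a central element $Z\in\cg$ act on $M$ as the identity.
Then $\exp(tZ)$ acts as $e^t$ in any globalization, while its distance from~$1$ is
$O(\sqrt t\,)$ as $t\to\infty$. So there is no non-zero $G$-continuous seminorm. In particular, the
joint continuity in~(a) is not covered by \cite[Proposition~B]{Glo}.\\[3mm]
{\bf Results concerning invariant differential equations}\\[3mm]
The substance of Theorem~A lies in the injectivity of~$\iota$ and in the exactness.
Both are statements about overdetermined systems of differential equations.\\[3mm]
{\bf Theorem D.} \emph{The functor $M\mapsto\Hom_U(M,\cO(G^\sharp))$ is exact on
$(\cg,\ck)$-modules, and the homomorphisms $M\to\cO(G^\sharp)$ separate the points of~$M$.
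In other words, the largest $(\cg,\ck)$-submodule of $\cO(G^\sharp)$ is an injective cogenerator.}\\[3mm]
Thus an invariant system $Du=f$ between homogeneous vector bundles on~$Y$ has a global
holomorphic solution whenever $f$ satisfies the invariant compatibility conditions.
For $G=\R^n$ this is the theorem of Ehrenpreis, Malgrange and Palamodov for entire
functions \cite{Ehr}. For solvable groups, Pirkovskii \cite{Pir} proved the related
fact that $\cO(G_\C)'$ is stably flat over~$U$. The analogous question for smooth functions on
Riemannian symmetric spaces was treated by Helgason \cite{Hel} for scalar operators, and by
Olbrich and Palmirotta \cite{OP} for systems on the hyperbolic plane. For general~$G$
the smooth analogue is false, as Lewy's operator on the Heisenberg group shows.
The role of $\Xi$ as a natural domain for orbit maps was discovered by Kr\"otz and Stanton \cite{KrS}.\\[3mm]
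{\bf Remark 2.} The proof of Theorem~D uses no Fourier transform. We fibre $Y$ over an open
subset $X$ of a complex symmetric space, with nilpotent fibres, and exhaust $X$ by strictly convex domains.
Under a non-isotropic magnification at a boundary point, the principal symbols of the system become almost constant.
Riquier's method \cite{Riq} then solves the system on large pieces of cylinders over
planar domains (Section~\ref{secpriv}). A sheaf-theoretic form of the Fantappi\'e--Martineau
duality (cf.\ \cite{APS}, \cite{DS}) passes from cylinders to convex sets. It loses a little
of the domain, but less than is gained by a bump in the manner of Andreotti and Grauert \cite{AnG}
(Section~\ref{secbump}). Section~\ref{secD} deals with the non-compact fibres and
completes the proof. The other results are deduced in Sections~\ref{secA} and~\ref{secC}.\\[3mm]
{\bf Basic notations.} We write $\D$ for the open unit disc, $B_\varrho\sub\C^n$ for the closed
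ball of radius~$\varrho$ about~$0$, and $L^\circ$ for the interior of a set~$L$.
For a power series $b$, we let $\|b\|$ be the sum of the moduli of its coefficients.

\section{Preliminaries for Theorem D}\label{secprel}

\begin{numba}\label{base}
Let $\cn:=[\cg,\rad]$, a nilpotent ideal, and let $\cz$ be an $\cs$-invariant complement to $\cn$
in~$\rad$. With $\cq:=\cz\oplus\cp$, we have
\begin{equation}\label{sym}
\cg=\ck\oplus\cq\oplus\cn\quad\mbox{and}\quad[\cq,\cq]\sub\ck\oplus\cn .
\end{equation}
Writing the elements of $R_\C$ as $\exp(y)\exp(\zeta)$ with $y\in\cn_\C$ and $\zeta\in\cz_\C$, we identify
\[
Y=\cn_\C\times X,\qquad X:=\cz_\C\times\Xi .
\]
Let $\varpi\colon G^\sharp\to Y$ and $p\colon G^\sharp\to X$ be the projections.
If $K\sub S$ is the connected subgroup with Lie algebra~$\ck$, then
$S\times_K\Omega\to\Xi$ is a diffeomorphism \cite{AG}. Moreover, $\Xi$ is Stein \cite{BHH}.
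Hence $Y$ is a contractible Stein manifold, and $\varpi$ is a principal bundle whose
structure group is the universal covering of~$K_\C$.

The manifold $X$ is open in the symmetric space $\cz_\C\times S_\C/K_\C$. For $g\in G^\sharp$, the map
$Z\mapsto p(g\exp Z)$, defined for small $Z\in\cq_\C$, is a normal chart for the canonical connection.
Hessians refer to this connection.

Put $n:=\dim\cq$ and $N:=n+\dim\cn$. In proving Theorem~D, we may assume that $n\geq1$.
Otherwise replace $G$ with $G\times\R$ and let the new factor act trivially on the modules.
\end{numba}
The three lemmas of this section are proved in Appendix~\ref{app}.

\begin{la}\label{exh}
There is a smooth, proper function $\phi\colon X\to[0,\infty[$ with just one critical point~$x_0$,
such that $\Hess\phi$ is positive definite on $\ker d\phi$ at each point
and the sets $\Omega_s:=\{\phi<s\}$ are Stein.
\end{la}
We fix such a function and put $X_s:=\{\phi\leq s\}$. All levels $s$ will be larger than $\phi(x_0)$.

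\begin{numba}\label{fibre}
Choose a basis $(Z_j)$ of $\cn$ adapted to the lower central series
$\cn=\cn^1\supseteq\cn^2\supseteq\cdots$, and put $d_j:=k^2$ if $Z_j\in\cn^k\setminus\cn^{k+1}$.
Then $Z_k$ can occur in $[Z_i,Z_j]$ only if $d_k>d_i+d_j$, and in $[\cg,Z_j]$ only if $d_k\geq d_j$.
For $a\in\R$, define $T_a\colon\C^{N-n}\to\cn_\C$ by $T_ay:=\sum_je^{ad_j}y_jZ_j$. For open $V\sub X$, put
\[
\Delta_a:=T_a(\D^{N-n}),\qquad Y(V,a):=\Delta_a\times V,\qquad Y(V,-\infty):=\emptyset .
\]
Let $g\in G^\sharp$, and let $Z$ range over a compact subset of the domain of the normal chart. The
$\cn_\C$-coordinate of $\varpi(g\exp y\exp Z)$ is $y'=\log(\exp(\Ad(g)y)\exp y_0(Z))$,
with $y_0(Z)$ bounded. By the Campbell--Hausdorff formula, there is $C$ such that, for all $a\geq0$,
\begin{equation}\label{compar}
y\in\Delta_a\;\Rightarrow\;y'\in\Delta_{a+C}\qquad\mbox{and}\qquad
y'\in\Delta_a\;\Rightarrow\;y\in\Delta_{a+C}.
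\end{equation}
\end{numba}

\begin{numba}\label{complex}
For a finite-dimensional semisimple $\ck$-module $\tau$, the module
$U_\tau:=U\otimes_{U(\ck_\C)}\tau$ is projective among $(\cg,\ck)$-modules. It is filtered by degree, with
$\gr U_\tau=S(\cg_\C/\ck_\C)\otimes\tau$. For open $D\sub Y$, the space
$\Hom_U(U_\tau,\cO(\varpi^{-1}D))$ consists of the holomorphic sections over~$D$ of the
vector bundle $E_\tau$ associated with $\varpi$ and~$\tau^*$.

Until the end of Section~\ref{secD}, we fix a finitely generated $(\cg,\ck)$-module $M$ and a finite resolution
\[
0\to U_{\tau_d}\to\cdots\to U_{\tau_0}\to M\to0 .
\]
To obtain one, give $M$ a $\ck$-stable good filtration and lift a $\ck$-equivariant minimal free
resolution of $\gr M$ over $S(\cg_\C/\ck_\C)$.
The resolution yields a complex of holomorphic differential operators $E_{\tau_0}\to\cdots\to E_{\tau_d}$.
Let $\cC(D)$ be the total complex of its Dolbeault resolution over~$D$, a bounded complex of
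Fr\'echet spaces. Then
\[
H^0\cC(D)=\Hom_U(M,\cO(\varpi^{-1}D))=:\cS(D).
\]
If $D$ is Stein, then $\cC(D)$ is quasi-isomorphic to its subcomplex of holomorphic sections.
For $D\sub D'$, we let $\cC(D',D)$ be the total complex of $\cC(D')\to\cC(D)$, which computes
relative cohomology.
\end{numba}

\begin{numba}\label{Phi}
We shall treat solvability and approximation together. For a complex ${\cal B}$ of Fr\'echet spaces, put
\[
\Phi{\cal B}:={\cal B}[1]\oplus{\cal B}^\N/c_0({\cal B}),\quad\mbox{so that}\quad
H^q\Phi{\cal B}=H^{q+1}{\cal B}\oplus H^q\big({\cal B}^\N/c_0({\cal B})\big).
\]
Here $c_0$ denotes null sequences. These lift along surjections of Fr\'echet spaces.
Hence $\Phi$ is exact and preserves quasi-isomorphisms.
\end{numba}
The next lemma is a form of the convergence part of Riquier's theorem.

\begin{la}\label{major}
Let $0<t\leq1$ and $D:=\{w\in\C^N\colon\sum_j|w_j|<t\}$. Assume that $v\in\C[[w]]^r$ satisfies finitely many equations
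\begin{equation}\label{riq}
\partial^{\alpha_i}v_{l_i}+\sum_{l=1}^r\sum_{|\beta|\leq|\alpha_i|}b_{i\beta l}\,\partial^\beta v_l=f_i,
\qquad\mbox{where}\quad\sum_{l=1}^r\sum_{|\beta|=|\alpha_i|}\|b_{i\beta l}\|\leq\frac12,
\end{equation}
all $\|b_{i\beta l}\|$ are finite and $f_i\in\cO(D)$. If
$v\in\cO(D)^r+\sum_i\C[[w]]\,w^{\alpha_i}e_{l_i}$, then $v\in\cO(D)^r$.
\end{la}
Let $\bP$ be the projective space of linear forms on $\C^n$. Given $\ve>0$, put
$\Theta(w):=w/(1+\ve w_1)$. We call $L\sub\C^n$ \emph{$\Theta$-convex} if $L=\Theta(L_0)$ for a non-empty,
compact, convex set $L_0$ in the domain of~$\Theta$. The following facts belong to the theory of
$\C$-convexity \cite{APS}.

\begin{la}\label{cconv}
Let $L$ be $\Theta$-convex.
\begin{itemize}
\item[\rm(a)] For $z\in\C^n\setminus L$, the open set $\{\ell\in\bP\colon\ell(z)\notin\ell(L)\}$ is
non-empty and contractible.
\item[\rm(b)] For each linear form $\ell\neq0$, the Jordan domains with analytic boundary which
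contain $\ell(L)$ form a neighbourhood basis of $\ell(L)$.
\end{itemize}
\end{la}

\section{Solvability in magnified charts}\label{secpriv}
For open sets $V\sub V'\sub X$, $b\in\R$ and $-\infty\leq a\leq b$, let $\cC(V',V;b,a)$ be the total complex of
\[
\cC(Y(V',b))\to\cC(Y(V',a))\oplus\cC(Y(V,b))\to\cC(Y(V,a)),
\]
with the three terms placed in degrees $0,1,2$.

\begin{numba}\label{defpriv}
We call the pair $(V',V)$ \emph{privileged} if, for all open sets $W\Subset V$ and $W'\Subset V'$ with $W\sub W'$,
there is $C>0$ such that the restriction map
\[
\cC(V',V;b,a)\to\cC(W',W;b-C,a'),\qquad a':=a-C(1+b-a),
\]
induces zero on $H^q\Phi$ for all $q\geq1$. This is required whenever $a'\geq C$, and also whenever
$a=a'=-\infty$ and $b\geq2C$. The set $V$ may be empty.

A \emph{magnifying sequence} is a sequence of charts $\kappa_\nu(z)=p(g_\nu\exp A_\nu z)$ of~$X$,
where the $g_\nu$ lie in a compact subset of $G^\sharp$ and the $A_\nu\colon\C^n\to\cq_\C$ are linear
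isomorphisms with $\|A_\nu^{-1}\|\,\|A_\nu\|^3\to0$. Then $A_\nu\to0$. So, on any given ball,
$\kappa_\nu$ is defined and injective for large~$\nu$.
\end{numba}

\begin{prop}\label{local}
Every magnifying sequence has a subsequence with the following property. Let $\ell\neq0$ be a linear form
on~$\C^n$, let $O\sub\C$ be a Jordan domain with analytic boundary, and let $L\sub\ell^{-1}(O)$ and
$L'\sub\C^n$ be compact. Then there are bounded, connected, open sets $P\sub P'$ in $\C^n$ with
$L\sub P\sub\ell^{-1}(O)$ and $L'\sub P'$, such that for all large~$\nu$:
\begin{itemize}
\item[\rm(a)] The pairs $(\kappa_\nu P',\kappa_\nu P)$ and $(\kappa_\nu P',\emptyset)$ are privileged.
\item[\rm(b)] If $0\neq m\in M$, then $\varphi(m)\neq0$ for some $\varphi\in\cS(\cn_\C\times\kappa_\nu P')$.
\end{itemize}
\end{prop}
\begin{proof}
Put $\tau:=\bigoplus_j\tau_j$ and $Q:=\bigoplus_j\im(U_{\tau_{j+1}}\to U_{\tau_j})\sub U_\tau$.
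Then $M$ is a direct summand of $U_\tau/Q$. Fix a basis $t_1,\ldots,t_r$ of~$\tau$.
In limits, we let first $a\to\infty$ and then $\nu\to\infty$. ``Eventually'' means: for all large $\nu$
and all $a\geq a(\nu)$.\\[2.4mm]
Step 1. \emph{Coordinates.} For $x=(z,y)\in\C^n\times\C^{N-n}$, put
\[
\sigma(x):=g_\nu\exp(T_ay)\exp(A_\nu z).
\]
Use $A_\nu\oplus T_a$ to identify $\cg_\C/\ck_\C$ with $\C^N$, and hence $\gr U_\tau$ with
$\C[\xi_1,\ldots,\xi_N]^r$. Let $J(x)$ be the matrix whose columns are the classes of the
$\sigma^{-1}\partial_j\sigma$ modulo~$\ck_\C$. We claim that $J\to1$ uniformly on bounded sets.

Write $e(Z):=(1-e^{-\ad Z})/\ad Z$. In the $z$-directions,
$\sigma^{-1}\partial_j\sigma=e(A_\nu z)A_\nu e_j$. By~(\ref{sym}), its $\cq_\C$-component is
$A_\nu e_j+O(\|A_\nu\|^3)$. Its $\cn_\C$-component does not depend on~$a$, and $T_a^{-1}\to0$.
In the $y$-directions, $\sigma^{-1}\partial_j\sigma=e^{-\ad A_\nu z}e(T_ay)T_ae_j\in\cn_\C$.
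By the choice of the $d_j$, we have $T_a^{-1}\ad(T_ay)T_a\to0$, and
$T_a^{-1}e^{-\ad A_\nu z}T_a=1+O(\|A_\nu\|)$ for $a\geq0$. The claim follows.

A local section $\varphi$ of $E_\tau$ is described by the arbitrary holomorphic function
$u=(\varphi(t_l)\circ\sigma)_{l\leq r}$. For $m\in U_\tau$,
\begin{equation}\label{recur}
\partial_j(\varphi(m)\circ\sigma)(x)=\varphi\big((\sigma^{-1}\partial_j\sigma)(x)\,m\big)(\sigma(x)).
\end{equation}
Since $\ck$ preserves the filtration and $J$ is eventually invertible, induction on $\deg m$ gives
$\varphi(m)\circ\sigma=D_mu$ for a holomorphic differential operator $D_m$ of order $\deg m$.
Its principal symbol is the class of $m$ in $\C[\xi]^r$, with $\xi$ replaced by $\xi J(x)^{-1}$.
By~(\ref{recur}), $\partial_j\circ D_m$ is a combination of operators $D_{Zm}$, $Z\in\cg$, with
holomorphic coefficients.\\[2.4mm]
Step 2. \emph{The limit module.} Our identification turns $\gr Q$ into a graded submodule
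$\cN_{\nu,a}\sub\C[\xi]^r$. In each degree, $\cN_{\nu,a}$ is a point of a Grassmannian which depends rationally
on~$e^a$. So it converges as $a\to\infty$. Pass to a subsequence along which these limits converge in
each degree as $\nu\to\infty$. This is the subsequence in the statement.
The limit $\cN$ is a graded submodule with the Hilbert function of $\gr Q$. By Step~1:
\begin{itemize}
\item[$(*)$] For each homogeneous $h\in\cN$, there are elements $m=m_{\nu,a}\in Q$ of degree $\deg h$
such that the principal part of $D_m$ tends to $h(\partial)$, uniformly on bounded sets.
\end{itemize}
This survives a fixed affine change of~$z$, if $\cN$ is transformed accordingly. We may therefore assume
that $\ell=z_1$ and $0\in O$. Let $f\colon\D\to O$ be a Riemann map with $f(0)=0$. It extends to a
univalent map near~$\wb\D$.\\[2.4mm]
Step 3. \emph{Choice of $P$ and $P'$.} Let $\omega_1:=0$, and let
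$\omega_2,\ldots,\omega_N,\gamma_1,\ldots,\gamma_r$ be positive and rationally independent. Give
$\xi^\alpha e_l$ the weight $\omega\cdot\alpha+\gamma_l$. Distinct monomials of equal degree have distinct
weights. The monomials of least weight in the non-zero homogeneous elements of $\cN$ span a submodule
$\cL$ with the same Hilbert function as~$\cN$. Choose finitely many homogeneous $h_i\in\cN$ whose
monomials $\xi^{\alpha_i}e_{l_i}$ of least weight generate~$\cL$, and let $m_i\in Q$ correspond to $h_i$ as in~$(*)$.

For large $\lambda$ and $\varrho$, put $u_l=\lambda^{-\gamma_l}v_l$ and consider the two substitutions
\[
\mbox{(I)}\quad x_1=f(w_1),\;\;x_j=\lambda^{\omega_j}w_j\;\;(j\geq2);\qquad\quad
\mbox{(II)}\quad x_j=\varrho\lambda^{\omega_j}w_j\;\;(j\geq1).
\]
Under (I), the term $\partial_x^\beta u_l$ becomes
$\lambda^{-\omega\cdot\beta-\gamma_l}f'(w_1)^{-\beta_1}\partial_w^\beta v_l$ plus terms of lower order.
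Divide $h_i(\partial)$ by the coefficient of $\partial_w^{\alpha_i}v_{l_i}$. The norms $\|\cdot\|$ of the other
coefficients of top order then tend to $0$ as $\lambda\to\infty$. The same holds for~(II), where these
coefficients do not depend on~$\varrho$. Fix $\lambda$ so large that, for each $i$ and both substitutions, the norms sum to
at most~$\frac14$, and that
\[
L\sub P:=\Big\{z\in O\times\C^{n-1}\colon|f^{-1}(z_1)|+\sum_{j=2}^n\lambda^{-\omega_j}|z_j|<1\Big\}.
\]
Then fix $\varrho>1+\sup|f|$ such that $L'\sub P':=\{z\colon\sum_{j\leq n}\lambda^{-\omega_j}|z_j|<\varrho\}$.
By $(*)$ and Cauchy's estimates, the equations $D_{m_i}u=f_i$ eventually take the form~(\ref{riq}) under both
substitutions, after multiplication by a unit.

From now on $\nu$ is large and fixed, and all parameters $a,b$ are at least $a(\nu)$.
For $0<t\leq1$, let $tP_a\sub Y$ be the image of $\{\sum_{j\leq N}|w_j|<t\}$ under (I) and
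$\varpi\circ\sigma$. Define $P'_a$ in the same way from (II), with $t=1$, and let $tP\sub P$ be the
base of $tP_a$. These sets are Stein, and $P_a\sub P'_a$.\\[2.4mm]
Step 4. \emph{Solving the system.} Let $\wt\cL:=\sum_i\C[[x]]x^{\alpha_i}e_{l_i}$. This module does not
change if we vary~$a$ or substitute (I) or (II), since each coordinate is only multiplied by a unit.
We claim that
\begin{equation}\label{bij}
\wt\cL\to Q^*,\qquad u\mapsto\big(m\mapsto D_mu(0)\big)
\end{equation}
is a bijection onto the algebraic dual. For each~$k$, it induces a map from the $k$-jets of elements of
$\wt\cL$ to $(Q_{\leq k})^*$, and these spaces have the same dimension. Suppose that $u\in\wt\cL$ vanishes at $0$ to
the exact order $j\leq k$ and annihilates $Q_{\leq k}$. Then all derivatives of $D_{m_i}u$ of order at most $k-|\alpha_i|$
vanish at~$0$. By~(\ref{riq}), each derivative of $v$ of order~$j$ at~$0$ is at most half as large as the largest one. This is absurd.
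So the induced maps are bijective, and the claim follows.

Let $D$ be one of the sets $tP_a$, $P'_a$. Let $\psi\in\Hom_U(Q,\cO(\varpi^{-1}D))$ and $u^0\in\cO(D)^r$.
By~(\ref{bij}), there is a unique $u\in u^0+\wt\cL$ with $D_mu(0)=\psi(m)(\sigma(0))$ for all $m\in Q$.
As $\psi$ also satisfies~(\ref{recur}), we get $D_mu=\psi(m)\circ\sigma$ as formal series.
By Lemma~\ref{major}, $u$ converges on~$D$. Thus $\psi$ extends to~$U_\tau$. In view of the definition of~$Q$,
\begin{equation}\label{acyc}
H^q\cC(D)=0\qquad\mbox{for $q\geq1$.}
\end{equation}
For $\psi=0$, write $u=\Lambda u^0$. The operator $\Lambda$ is defined on all formal series and does not
depend on~$D$. The $k$-jet of $\Lambda u^0$ depends only on that of~$u^0$. By the closed graph theorem,
$\Lambda$ is a continuous projection from $\cO(D)^r$ onto $\Hom_U(U_\tau/Q,\cO(\varpi^{-1}D))$. Hence
$\cS(D)$ is a retract of $\cO(D)^r$, compatibly with all restriction maps between our sets~$D$.

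We can now prove (b). Choose a linear form on $U_\tau/Q$ which does not vanish on~$m$.
Since $J(0)$ is invertible, this form is given by $m'\mapsto D_{m'}u(0)$ for a formal series~$u$, and $\Lambda u=u$.
Let $u^0$ be a Taylor polynomial of $u$ of high degree. Then $\Lambda u^0$ converges on
$\bigcup_aP'_a=\cn_\C\times\kappa_\nu P'$, and it defines a homomorphism which does not annihilate~$m$.\\[2.4mm]
Step 5. \emph{A splitting.} Let $0<t<1$. We show that there is $C$ with the following property. If $b\geq a$ and
$a':=a-C(1+b-a)$, then each $u\in\cO(P_a)$ can be written as
\begin{equation}\label{split}
u=u'+u''\quad\mbox{on $tP_{a'}$, with $u'\in\cO(P'_{a'})$ and $u''\in\cO(tP_b)$.}
\end{equation}
Use the coordinates $(z,y)$ belonging to the parameter~$0$ for all sets, and fix $t_1\in\,]t,1[$.
There is $c>0$, independent of~$a$, such that $\wb{t_1P}\times\wb{\Delta_{a-c}}\sub P_a$ and
$P'_a\sub P'\times\Delta_{a+c}$. Expand $u=\sum_\beta u_\beta(z)y^\beta$ and put
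$[\beta]:=\sum_jd_j\beta_j$. Then $s_\beta:=\sup_{t_1P}|u_\beta|=O(e^{-(a-c)[\beta]})$.

Polynomials in $w$ are dense in $\cO(P)$, and $f^{-1}$ is a limit of polynomials on~$O$. So $P$ is a Runge domain
and $\wb{tP}$ is polynomially convex. By the Bernstein--Walsh--Siciak theorem \cite{Sic}, the functions in the unit ball of
$H^\infty(t_1P)$ are approximated on $\wb{tP}$ by polynomials of degree~$k$ with an error which decays geometrically
in~$k$. A polynomial of degree $k$ grows at most by a geometric factor from $tP$ to~$P'$.
Hence there is $c_1$ such that, for any numbers $j_\beta\geq0$, we find polynomials $p_\beta$ with
\[
\sup_{tP}|u_\beta-p_\beta|\leq c_1e^{-j_\beta}s_\beta\qquad\mbox{and}\qquad
\sup_{P'}|p_\beta|\leq c_1e^{c_1j_\beta}s_\beta .
\]
Take $j_\beta:=(b-a+2c)[\beta]$. Then $u'':=\sum(u_\beta-p_\beta)y^\beta$ converges on
$tP\times\Delta_{b+c}$, and $u':=\sum p_\beta y^\beta$ converges on $P'\times\Delta_{a-c-c_1(b-a+2c)}$.
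This gives~(\ref{split}). By the open mapping theorem, a null sequence can be split into two null sequences.\\[2.4mm]
Step 6. \emph{Proof of} (a). Given $W$ and $W'$, choose $t<1$ with $W\Subset\kappa_\nu(tP)$.
By~(\ref{compar}), there is $c$ such that, for large~$a$,
\[
Y(W,a-c)\sub tP_a\sub P_a\sub Y(\kappa_\nu P,a+c),\qquad
Y(W',a-c)\sub P'_a\sub Y(\kappa_\nu P',a+c).
\]
So the map in \ref{defpriv} factors through total complexes formed with the sets of Step~3.
By (\ref{acyc}), \ref{Phi} and the retraction of Step~4, it suffices to show that the restriction map
\[
\begin{array}{ccccc}
\cO(P'_b)&\to&\cO(P'_a)\oplus\cO(P_b)&\to&\cO(P_a)\\
\downarrow&&\downarrow&&\downarrow\\
\cO(P'_b)&\to&\cO(P'_{a'})\oplus\cO(tP_b)&\to&\cO(tP_{a'})
\end{array}
\]
induces zero on $H^q\Phi$ for $q\geq1$. The splitting (\ref{split}) kills $H^2$, both for the complex and for
its sequences modulo null sequences.

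It remains to treat a sequence $(u_k',u_k'')$ in the middle term with
$u_k'-u_k''\to0$ on~$P_a$. Split this null sequence. After subtracting null sequences, we may assume that
$u_k'\in\cO(P'_{a'})$ and $u''_k\in\cO(tP_b)$ agree on~$tP_{a'}$. Their Taylor polynomials with respect to $y$ then coincide
and lie in $\cO(P'_b)$. They converge to $u_k'$ on $P'_{a'}$ and to $u_k''$ on~$tP_b$. So the sequence is a coboundary
modulo null sequences.

If $V=\emptyset$ or $a=-\infty$, only $\cO(P'_b)$ and at most one other term remain. The differential then has dense image, since
polynomials are dense. Hence $H^q\Phi=0$ for $q\geq1$.
\end{proof}

\section{From privileged pairs to sublevel sets}\label{secbump}
In this section, $F$ is a bounded complex of presheaves of vector spaces on~$X$. We assume that each
$F^q$ is a presheaf of $C^\infty$-modules and satisfies the sheaf axiom for finite covers.
The associated sheaves $\wt F^q$ are soft. For compact $L$, the usual shrinking argument gives
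$\Gamma(L,\wt F)=\varinjlim_{V\supseteq L}F(V)=:F(L)$.

For sets $L\sub L'$ which are both open or both compact, let $H^q(L',L)$ be the cohomology of the total complex of
$F(L')\to F(L)$, and put $H^q(L'):=H^q(L',\emptyset)$. In the compact case,
\begin{equation}\label{exc}
H^q(L',L)=H^q(X,\wt F\otimes\C_{L'\setminus L})
\end{equation}
depends only on $L'\setminus L$. We use the operations on sheaves as in \cite[Chapters~II and~III]{KSa}.
Our hypothesis is:
\begin{itemize}
\item[(P)] If $(V',V)$ is privileged and $L\sub L'$ are compact sets with $L\sub V$ and $L'\sub V'$, then
$H^q(V',V)\to H^q(L',L)$ is zero for $q\geq1$.
\end{itemize}

\begin{prop}\label{global}
Assume {\rm(P)}.
\begin{itemize}
\item[\rm(a)] The map $H^q(X_t)\to H^q(X_s)$ is zero for $q\geq1$ and $s<t$.
\item[\rm(b)] The image of $H^0(X_t)\to H^0(X_s)$ is the same for all $t>s$.
\end{itemize}
\end{prop}
The proof needs two lemmas, in which (P) is assumed.

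\begin{la}\label{radon}
Let $(\kappa_\nu)$ be a magnifying sequence with the property in Proposition~{\rm\ref{local}}. Let
$L\sub L'$ and $L_1\sub L_1'$ be $\Theta$-convex, with $L\sub L_1^\circ$ and $L'\sub(L_1')^\circ$.
Then, for large~$\nu$, the map
\[
H^q(\kappa_\nu L_1',\kappa_\nu L_1)\to H^q(\kappa_\nu L',\kappa_\nu L)
\]
is zero for all $q\geq1$.
\end{la}
\begin{proof}
We omit $\kappa_\nu$ from the notation. We first prove:
\begin{itemize}
\item[$(**)$] If $L\sub L_1^\circ$ are $\Theta$-convex and $B\supseteq L_1$ is a closed ball, then there is a ball
$B'\supseteq B$ such that $H^q(B',L_1)\to H^q(B,L)$ is zero for $q\geq1$ and large~$\nu$.
\end{itemize}
Let $d:=2n-2=\dim_\R\bP$, and consider the locally closed set
\[
I:=\{(\ell,z)\in\bP\times B\colon\ell(z)\notin\ell(L)\}\sub\bP\times\C^n .
\]
Let $\pi_1,\pi_2$ be the projections. By Lemma~\ref{cconv}\,(a), the fibres of $I\to B\setminus L$ are contractible
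open subsets of~$\bP$. Integration over them therefore gives an isomorphism
$R\pi_{2*}\C_I\cong\C_{B\setminus L}[-d]$. By the projection formula,
\[
H^q(B,L)\cong H^{q+d}(\bP\times\C^n,\pi_2^{-1}\wt F\otimes\C_I).
\]
The Leray spectral sequence of $\pi_1$ computes the right hand side from the groups $H^i(\bP,{\cal R}^j)$ with
$i+j=q+d$. By proper base change, the sheaf ${\cal R}^j={\cal R}^j(B,L)$ has the stalks
\[
{\cal R}^j_\ell=H^j\big(B,B\cap\ell^{-1}\ell(L)\big).
\]
All of this is natural with respect to inclusions of pairs. Only $0\leq i\leq d$ occurs, so $j\geq1$ if $q\geq1$.

Let $\ell_0\in\bP$. By Lemma~\ref{cconv}\,(b), there is a Jordan domain $O\supseteq\ell_0(L)$ with analytic boundary and
$\wb O\sub\ell_0(L_1^\circ)$. Apply Proposition~\ref{local} to the compact sets
$B\cap\ell_0^{-1}\ell_0(L)$ and~$B$, obtaining $P\sub P'$. For all $\ell$ near~$\ell_0$, we have
\[
B\cap\ell^{-1}\ell(L)\sub P\sub\ell^{-1}\ell(L_1).
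\]
As $\bP$ is compact, finitely many pairs $(P',P)$ serve all~$\ell$. Let $B'$ contain these sets~$P'$.
By~(P), the morphism ${\cal R}^j(B',L_1)\to{\cal R}^j(B,L)$ is zero on all stalks for $j\geq1$ and large~$\nu$.
Hence $H^q(B',L_1)\to H^q(B,L)$ strictly raises the Leray filtration, which has at most $d+1$ steps.
By thickening $\Theta^{-1}(L)$, we can insert arbitrarily many $\Theta$-convex sets between $L$ and~$L_1$, each in the
interior of the next. Composing $d+1$ maps of the above kind, we obtain~$(**)$.

Now insert a pair $(L_2',L_2)$ between $(L',L)$ and $(L_1',L_1)$ by thickening. Using $(**)$, choose balls
$L_1'\sub B\sub B'\sub B''$ such that $H^q(B',L_2)\to H^q(B,L)$ and $H^{q+1}(B'',L_1')\to H^{q+1}(B',L_2')$ are zero.
By the exact sequences of the triples, the restriction of a class in $H^q(L_1',L_1)$ to $(L_2',L_2)$ comes from
$H^q(B',L_2)$. It therefore vanishes on $(L',L)$.
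\end{proof}

\begin{la}\label{bump}
Let $s_0>\phi(x_0)$ and $0<\eta<s_0-\phi(x_0)$. Then there is $\gamma\in\,]0,\eta[$ such that
\[
H^q(X_{s_0+\eta},X_{s_0-\gamma})\to H^q(X_{s_0+\gamma},X_{s_0-\eta})
\]
is zero for all $q\geq1$.
\end{la}
\begin{proof}
Step 1. \emph{Charts.} For each point $x$ of the compact hypersurface $\Sigma:=\{\phi=s_0\}$, choose
$g_x\in p^{-1}(x)$ and a basis $e_1,\ldots,e_n$ of~$\cq_\C$ such that $d\phi(x)=\Rea dz_1$ in the corresponding
normal coordinates. We take these data from compact sets. For small $\delta>0$, put
\[
\kappa_x(z):=p\big(g_x\exp(\delta^2z_1e_1+\delta z_2e_2+\cdots+\delta z_ne_n)\big).
\]
Every sequence of such charts with $\delta\to0$ is magnifying. With $z':=(z_2,\ldots,z_n)$,
\begin{equation}\label{model}
\delta^{-2}(\phi(\kappa_x(z))-s_0)=\Rea z_1+\theta_x(z')+O(\delta)
\end{equation}
on bounded sets, uniformly in~$x$. By Lemma~\ref{exh}, the $\theta_x$ lie in a compact set of positive definite real
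quadratic forms.

In a fixed finite holomorphic atlas, consider the sets
\[
\{x'\colon|x'-x|\leq C\delta,\;|\partial\phi(x)(x'-x)|\leq C\delta^2\}.
\]
Each $\kappa_x(B_\varrho)$ is contained in such a set with $C=C(\varrho)$, and conversely, for small~$\delta$.
Since $\partial\phi$ is Lipschitz, we get the familiar engulfing property: for each $\varrho$ there is $\varrho'$ such that, for
small~$\delta$,
\[
\kappa_x(B_\varrho)\cap\kappa_{x'}(B_\varrho)\neq\emptyset\quad\Rightarrow\quad
\kappa_{x'}(B_\varrho)\sub\kappa_x(B_{\varrho'}).
\]
Moreover, the volume of $\kappa_x(B_\varrho)$ is comparable to~$\delta^{2n+2}$.\\[2.4mm]
Step 2. \emph{Bumps.} Take a maximal family of points $x_i\in\Sigma$ such that the sets $\kappa_{x_i}(B_1)$ are disjoint.
By Step~1, there are $\varrho\geq1$, $c_0\in\,]0,1]$ and $\mu\in\N$, all independent of~$\delta$, with two properties.
The sets $\kappa_{x_i}(B_\varrho)$ cover $\{|\phi-s_0|\leq c_0\delta^2\}$, and each $\kappa_{x_i}(B_{5\varrho})$ meets
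fewer than $\mu$ of the others. Divide the indices into $\mu$ classes, so that the sets $\kappa_{x_i}(B_{5\varrho})$ are disjoint
within each class.

Let $\chi\colon\C^n\to[0,1]$ be smooth, equal to $1$ on $B_\varrho$ and supported in~$B_{2\varrho}$.
Let $\chi_k$ be the sum of the functions $\chi\circ\kappa_{x_i}^{-1}$ over the first $k$ classes.
By engulfing and Cauchy's estimates, the functions $\chi_k\circ\kappa_{x_i}$ are bounded in $C^3(B_{5\varrho})$,
independently of $i$, $k$ and~$\delta$. For a constant $c\in\,]0,c_0]$, to be chosen presently, define the compact sets
\[
X^k(t):=\{\phi-s_0\leq\delta^2(t+c\chi_k)\}\qquad(0\leq k\leq\mu,\;-c\leq t\leq0).
\]
Then
\begin{equation}\label{sandw}
X^0(t)=X_{s_0+t\delta^2}\qquad\mbox{and}\qquad
X_{s_0+(t+c)\delta^2}\sub X^\mu(t)\sub X_{s_0+\mu c\delta^2}.
\end{equation}
Step 3. \emph{Choice of $\ve$ and $c$.} For $z=\Theta(w)$ and $\vartheta:=\arg(1+\ve w_1)$, we have
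\[
|1+\ve w_1|^2\big(\Rea z_1+\theta_x(z')\big)=\Rea w_1+\ve|w_1|^2+\theta_x(e^{-i\vartheta}w').
\]
On $B_{4\varrho}$, the second derivative of the right hand side in a direction $v$ is
\[
2\ve|v_1|^2+2\theta_x(e^{-i\vartheta}v')+O(\ve|v_1||v'|+\ve^2|v_1|^2).
\]
Fix $\ve$ so small that this is positive definite, uniformly in~$x$, and that
$B_{2\varrho}\sub\Theta(B_{3\varrho})$ and $\Theta(B_{4\varrho})\sub B_{5\varrho}$.
Next fix $c$ so small that the function remains convex after subtraction of
$|1+\ve w_1|^2(t+c\psi(\Theta(w)))$, whenever $-c\leq t\leq0$ and $\psi\geq0$ obeys the $C^2$-bound from Step~2.
Then the sets
\begin{equation}\label{lens}
\{z\in\Theta(B_{j\varrho})\colon\Rea z_1+\theta(z')\leq t+c\psi(z)\}\qquad(j=3,4)
\end{equation}
are $\Theta$-convex, for all $\theta$ in the closure of $\{\theta_x\colon x\in\Sigma\}$. (They contain $(-1,0,\ldots,0)$.)\\[2.4mm]
Step 4. \emph{One class of bumps.} We claim that for fixed $-c\leq t'<t\leq0$ and all small~$\delta$, the maps
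\begin{equation}\label{onecl}
H^q(X^k(t),X^{k-1}(t))\to H^q(X^k(t'),X^{k-1}(t'))\qquad(q\geq1,\;1\leq k\leq\mu)
\end{equation}
are zero. By~(\ref{exc}), such a map is a direct sum over the indices $i$ of the $k$-th class. To compute the $i$-th summand, we
may intersect the sets on the left with $\kappa_{x_i}\Theta(B_{4\varrho})$, and those on the right with
$\kappa_{x_i}\Theta(B_{3\varrho})$.

If the claim fails, we find fixed $k$ and~$q$, and a sequence of charts $\kappa_\nu$ with $\delta_\nu\to0$, whose summands
are all non-zero. After passing to a subsequence, $(\kappa_\nu)$ has the property in Proposition~\ref{local}, the forms
$\theta_x$ converge to some~$\theta$, and $\chi_{k-1}\circ\kappa_\nu\to\psi$ and $\chi_k\circ\kappa_\nu\to\psi'$
in $C^2(B_{5\varrho})$. Pick $t'<t_1<t_2<t$. Let $L,L'$ be the sets (\ref{lens}) for $\psi,\psi'$ with $j=3$ and level~$t_1$.
Let $L_1,L_1'$ be those with $j=4$ and level~$t_2$. By~(\ref{model}), for large $\nu$ the summand factors through
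$H^q(\kappa_\nu L_1',\kappa_\nu L_1)\to H^q(\kappa_\nu L',\kappa_\nu L)$. This contradicts Lemma~\ref{radon}.\\[2.4mm]
Step 5. \emph{Conclusion.} Fix $-c/4=t_0>t_1>\cdots>t_\mu=-c/2$. Take $\delta$ so small that $\mu c\delta^2<\eta$ and that (\ref{onecl}) vanishes for consecutive~$t_k$.
By the exact sequence of a triple, a class in $H^q(X^\mu(t_{k-1}),X^{k-1}(t_{k-1}))$ restricts at the level $t_k$ to a class
which comes from $H^q(X^\mu(t_k),X^k(t_k))$. After $\mu$ steps, we see that
\[
H^q(X^\mu(t_0),X^0(t_0))\to H^q(X^\mu(t_\mu),X^0(t_\mu))
\]
is zero. By~(\ref{sandw}), the map in the lemma factors through this one if $\gamma:=c\delta^2/4$.
\end{proof}

\noindent
{\bf Proof of Proposition~\ref{global}.}
(a) Let $\xi\in H^q(X_t)$. Apply Proposition~\ref{local} to charts centred at $x_0$, with $A_\nu=\nu^{-1}A_1$.
It gives arbitrarily small neighbourhoods $V'$ of $x_0$ such that $(V',\emptyset)$ is privileged.
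By~(P), $\xi$ vanishes on $X_s$ for $s$ near~$\phi(x_0)$. Let $s_0$ be the supremum of all $s<t$ such that $\xi$
vanishes on~$X_s$. If $s_0<t$, apply Lemma~\ref{bump} with $\eta<t-s_0$. The restriction of $\xi$ to $X_{s_0+\eta}$ comes from
$H^q(X_{s_0+\eta},X_{s_0-\gamma})$. So $\xi$ vanishes on $X_{s_0+\gamma}$, a contradiction.

(b) Let $\xi\in H^0(X_s)$ extend to some $X_t$ with $t>s$, and let $s_0$ be the supremum of all such~$t$. If $s_0<\infty$, apply
Lemma~\ref{bump} with $\eta<s_0-s$, and let $\xi'\in H^0(X_{s_0-\gamma})$ extend~$\xi$.
The coboundary of $\xi'$ in $H^1(X_{s_0+\eta},X_{s_0-\gamma})$ vanishes on $(X_{s_0+\gamma},X_{s_0-\eta})$.
So the restriction of $\xi'$ to $X_{s_0-\eta}$ extends to $X_{s_0+\gamma}$, again a contradiction.\Punkt

\section{Proof of Theorem D}\label{secD}
For open $D\sub Y$, put $h^q(D):=H^q\Phi\cC(D)$. Abbreviate $h^q(s,a):=h^q(Y(\Omega_s,a))$.
In this section, $a$, $k$ and $C$ are non-negative integers.

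\begin{la}\label{three}
Given $s<t<t'$, there is $C$ such that:
\begin{itemize}
\item[\rm(a)] $h^q(t,a)\to h^q(s,a-C)$ is zero for $q\geq1$ and $a\geq2C$.
\item[\rm(b)] For $a\geq2C$, the image of $h^0(t,a)$ in $h^0(s,a-C)$ is contained in the image of $h^0(t',a-C)$.
\item[\rm(c)] For $k\geq2C$ and $a\geq k^2$, the image of $h^0(t',a)$ in $h^0(t,a-Ck)$ is contained in the image of
$h^0(t,a+k-C)$.
\end{itemize}
\end{la}
\begin{proof}
With restriction maps as bonding maps, define
\begin{align*}
F_1(V)&:=\varinjlim_C\;\prod_{a\geq2C}\Phi\cC\big(Y(V,a-C)\big),\\
F_2(V)&:=\varinjlim_C\;\prod_{k\geq2C,\;a\geq k^2}\Phi\cC\big(Y(V,a+k-C),Y(V,a-Ck)\big).
\end{align*}
The terms are $C^\infty(V)$-modules. For a cover of $V$ by two open sets, the Mayer--Vietoris sequences of smooth forms are split by a
partition of unity, and we have only applied additive functors. So $F_1$ and $F_2$ satisfy the sheaf axiom for finite covers.

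Both satisfy~(P). For $F_1$, this is the case $a=-\infty$ of \ref{defpriv}.
For $F_2$, represent a class of a privileged pair at the stage~$C$. Let $C_0$ be an integer which serves as the constant in \ref{defpriv} for
suitable neighbourhoods $W,W'$ of $L,L'$. Since $1+(a+k-C)-(a-Ck)\leq(C+2)k$ for $k\geq1$, the class vanishes on $(W',W)$ at the
stage $C':=C+C_0(C+2)$. The lower bound required in \ref{defpriv} holds, because $a-C'k\geq2C'^2$ for the indices at that stage.

By Proposition~\ref{global}, the maps $H^qF_i(\Omega_t)\to H^qF_i(\Omega_s)$ vanish for $q\geq1$, and
$H^0F_i(\Omega_t)$ and $H^0F_i(\Omega_{t'})$ have the same image in $H^0F_i(\Omega_s)$.
Suppose that (a) fails for every~$C$. Then, for some $q$ and infinitely many~$C$, we find pairwise distinct $a_C\geq2C$ and
classes in $h^q(t,a_C)$ which survive in $h^q(s,a_C-C)$. Together they form a class in $H^qF_1(\Omega_t)$ whose restriction to
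$\Omega_s$ survives at every stage. This is impossible, so (a) holds.

The same diagonal argument gives~(b). Applied to $F_2$, it shows that, for some~$C$, the map from
$H^1\Phi\cC(Y(\Omega_{t'},a+k),Y(\Omega_{t'},a))$ to $H^1\Phi\cC(Y(\Omega_t,a+k-C),Y(\Omega_t,a-Ck))$ is zero for all
$k\geq2C$ and $a\geq k^2$. The exact sequences of the pairs now yield~(c). All three assertions persist if $C$ is increased.
\end{proof}
Let $D=Y(\Omega_s,a_0)$ and $t>s$. Apply (b), and then (c) with $k=2C+1$. We see that, for large~$a$, the spaces
$h^0(t,a)$ and $h^0(t,a+1)$ have the same image in $h^0(D)$. By (b) with arbitrary~$t'$, this is also the image of
$h^0(t',b)$ for all $t'>t$ and $b\geq a$. Hence there is an exhaustion $D_0\Subset D_1\Subset\cdots$ of $Y$ by Stein sets
$D_j=Y(\Omega_{s_j},a_j)$ such that
\begin{itemize}
\item[(i)] $h^q(D_{j+1})\to h^q(D_j)$ is zero for $q\geq1$;
\item[(ii)] the image of $h^0(D_l)\to h^0(D_j)$ is the same for all $l>j$.
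\end{itemize}
Here $s_1$ may be taken as close to $\phi(x_0)$ as we wish.

\begin{la}\label{runge}
The maps $H^q\cC(D_{j+1})\to H^q\cC(D_j)$ are zero for $q\geq1$. Every element of $\cS(D_{j+1})$ is a limit, on~$D_j$,
of elements of $\cS(D_{j+2})$.
\end{la}
\begin{proof}
For $q\geq2$, the first assertion is part of~(i). Let $Z_j$ be the Fr\'echet space of holomorphic $1$-cocycles on~$D_j$, and
let $E\sub Z_{j+1}$ consist of those which are exact on~$D_j$. Then $E$ is the image of a Fr\'echet space, namely of the space of cocycles together with a primitive on~$D_j$.
By~(ii), we have $Z_{j+1}=E+Z_{j+2}|_{D_{j+1}}$. The restriction map $Z_{j+2}\to Z_{j+1}$ is compact.
A compact perturbation of a surjection between Fr\'echet spaces has closed image \cite{Swz}. So $E$ is closed.

Let $z\in Z_{j+2}$. Applying (i) to the constant sequence~$z$, we find $w_k\in\cC^0(D_{j+1})$ with $dw_k\to z$.
Since $D_{j+1}$ is Stein, $Z_{j+1}\oplus\cC^0(D_{j+1})$ maps onto the space of all $1$-cocycles, and this map is open. Hence
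$z-dw_k$ is cohomologous to some $z_k\in Z_{j+1}$ with $z_k\to0$. Then $z-z_k\in E$, and thus $z|_{D_{j+1}}\in E$.
We conclude that $E=Z_{j+1}$, which is the case $q=1$.

Finally, let $u\in\cS(D_{j+1})$. By (ii), applied to the constant sequence~$u$, there are $u_k\in\cC^0(D_{j+3})$ with $du_k\to0$ and
with $u_k\to u$ on~$D_j$. By the case $q=1$ and the open mapping theorem, there is a null sequence $(v_k)$ in $\cC^0(D_{j+2})$ with
$dv_k=du_k$. Then $u_k-v_k\in\cS(D_{j+2})$ tends to $u$ on~$D_j$.
\end{proof}
We finish with the Mittag-Leffler procedure. Let $z\in\cC^q(Y)$ be a cocycle, with $q\geq1$, and choose primitives $u_j$ on~$D_{j+1}$.
If $q\geq2$, then $u_{j+1}-u_j$ is exact on~$D_j$. Cutting off a primitive, we can successively arrange that $u_{j+1}=u_j$ on~$D_{j-1}$.
If $q=1$, we correct $u_{j+1}$ by an element of $\cS(D_{j+2})$ so that $|u_{j+1}-u_j|\leq2^{-j}$ on~$D_{j-1}$. In both cases, the $u_j$ converge to a
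primitive on~$Y$. So $H^q\cC(Y)=0$ for $q\geq1$.

Let ${\cal I}$ be the largest $(\cg,\ck)$-submodule of $\cO(G^\sharp)$. As $Y$ is Stein, we have shown that
${\rm Ext}^q(M,{\cal I})=0$ in the category of $(\cg,\ck)$-modules, for all finitely generated $M$ and all $q\geq1$.
By Baer's argument, ${\cal I}$ is injective: a homomorphism to ${\cal I}$ which is defined on a submodule $M'$ extends to $M'+Um$, because it extends from
$M'\cap Um$ to~$Um$.

By injectivity, it suffices to separate the points of finitely generated modules~$M$. Let $0\neq m\in M$.
Proposition~\ref{local}\,(b) gives a connected neighbourhood $V$ of $x_0$ and $\varphi\in\cS(\cn_\C\times V)$ with $\varphi(m)\neq0$.
By the identity theorem, $\varphi(m)$ is non-zero over every non-empty open subset. Choose the exhaustion with $\Omega_{s_1}\sub V$.
By repeated use of Lemma~\ref{runge}, $\varphi$ is a limit on $D_0$ of elements of $\cS(Y)=M^\vee$.
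One of these does not annihilate~$m$.\Punkt

\section{Proofs of Theorem A and Corollary B}\label{secA}
{\bf Proof of Theorem A.}
(a) Let $m_1,\ldots,m_k$ generate~$M$. Evaluation at these elements identifies $M^\vee$ with a closed subspace of
$\cO(G^\sharp)^k$. So $M^\vee$ is a nuclear Fr\'echet space, and $\wh M$ is a nuclear Silva space.
It is the direct limit of the Banach spaces $E_L$, for compact $L\sub G^\sharp$, which consist of the functionals
\[
\mu(\varphi)=\sum_i\int_L\varphi(m_i)\,d\mu_i
\]
given by complex measures $\mu_i$ on~$L$. For each $L$, there are an identity neighbourhood $V\sub G_\C$ and a compact set
$L'\sub G^\sharp$ such that the local left action of $G_\C$ is defined on $V\times L$ and has values in~$L'$. The formula
\[
(g\mu)(\varphi):=\sum_i\int_L\varphi(m_i)(gx)\,d\mu_i(x)\qquad(g\in V)
\]
extends the orbit map of $\mu$ to a map $V\to E_{L'}$, bounded by a multiple of the norm of~$\mu$. This map is holomorphic, since it is so
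when tested against the norming space~$M^\vee$. Thus the action of $G$ on $\wh M$ is separately continuous, and hence continuous,
as $\wh M$ is barrelled. Moreover, each $E_L$ maps continuously into $\wh M^\omega$. So $\wh M$ is analytic.

Let $q$ be a continuous seminorm on~$\wh M$, and exhaust $G$ by compact sets $L_j\sub L_{j+1}^\circ$. The seminorms
$q_j(\mu):=\sup_{g\in L_j}q(g\mu)$ are continuous. An LB-space has the countable neighbourhood property (see \cite[Remark~1]{Glo}).
So there is a continuous seminorm $q'$ with $q_j\leq c_jq'$ for all $j$ and suitable constants~$c_j$. Hence
$q(g\mu)\leq c(g)q'(\mu)$ for a continuous function $c$ on~$G$, and
\[
q\Big(\int_G\gamma(g)\,g\mu\,dg\Big)\leq q'(\mu)\int_G|\gamma(g)|\,c(g)\,dg\qquad\mbox{for $\gamma\in C^\infty_c(G)$.}
\]
The last integral is a continuous seminorm on $C^\infty_c(G)$. This proves joint continuity.

(b) We have $(g\iota(m))(\varphi)=\varphi(m)(g\cdot1)$. Differentiation shows that $\iota$ is $U$-linear.
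If $\iota(m)=0$, then every $\varphi(m)$ vanishes on the orbit $G\cdot1$. As this orbit is maximally totally real, $\varphi(m)=0$ for all~$\varphi$.
Thus $m=0$, by Theorem~D. If $\varphi\in M^\vee$ is annihilated by $\iota(M)$, then all derivatives of all $\varphi(m)$ vanish at~$1$,
so $\varphi=0$. Since $M^\vee$ is reflexive, $\iota(M)$ is dense.

(c) By Theorem~D, the sequence $0\to M_2^\vee\to M^\vee\to M_1^\vee\to0$ is exact. The strong dual of a short exact sequence of
Fr\'echet--Schwartz spaces is topologically exact \cite[\S26]{MV}.

(d) For $\lambda\in E'$, let $\varphi_\lambda(m)$ be the composition of $\lambda$ with the extended orbit map of~$T(m)$.
Then $\varphi_\lambda\in M^\vee$ by the identity theorem, and $\lambda(T(m))=\iota(m)(\varphi_\lambda)$. If $\lambda$ ranges over an equicontinuous set,
then $\varphi_\lambda$ stays bounded. So $T$ is continuous for the topology induced by~$\wh M$, and it has a unique continuous extension $\wh T$.
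By density, $\lambda(\wh T\mu)=\mu(\varphi_\lambda)$ for all~$\mu$. In particular,
$\lambda(\wh T(g\iota(m)))=\varphi_\lambda(m)(g\cdot1)=\lambda(gT(m))$. Hence $\wh T$ is equivariant.\Punkt\\[3mm]
{\bf Proof of Corollary B.}
The subgroup of $G_1$ generated by $\exp\ck$ is compact, so $K_1$ can be chosen as stated. Every
$(\cg,K_1)$-module is then a $(\cg,\ck)$-module. By Theorem~A, we need only show that $\Gamma$ acts trivially on~$\wh M$.
As $G_1/K_1$ is simply connected, the preimage of $K_1$ in $G$ is connected. Its Lie algebra $\ck_1$ is compact, so its exponential map
is surjective. Thus each $\gamma\in\Gamma$ has the form $\exp_GZ$ with $Z\in\ck_1$.
Since $Z$ acts locally finitely on~$M$, we get $\gamma\,\iota(m)=\iota(\exp_{G_1}(Z)m)=\iota(m)$ for all $m\in M$.
The assertion follows by density.\Punkt

\section{Proof of Proposition C}\label{secC}
The Fr\'echet space ${\cal E}:=\Hom_{(\cg,K_1)}(M,C^\infty(G_1))$ is the maximal globalization of the dual Harish-Chandra module,
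and its strong dual is the minimal globalization of~$M$ (see \cite{KSd}). By the open mapping theorem, it suffices to show that the injective
restriction map $M^\vee\to{\cal E}$ is onto. This is a version of the extension theorem of \cite{KrS}, and we include the argument.

Choose a surjection $U_\tau\to M$. An element of ${\cal E}$ is then a section of $E_\tau$ over $S/K\sub\Xi$. It is annihilated by a fixed
monic polynomial in the Casimir element. The principal symbol of this operator is scalar, and is a power of the Killing form.
Let $\rho\geq0$ be the $S$-invariant function on $\Xi$ defined in~(\ref{rho}) below. Its zero set is $S/K$, and $S$ acts cocompactly on its sublevel sets.
By~(\ref{drho}), its other level sets are smooth and non-characteristic.

Let $c\geq0$ be the supremum of the numbers such that all elements of ${\cal E}$ extend holomorphically to $\{\rho<c\}$, and suppose that $c<\infty$.
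Every element extends across each point of $\{\rho=c\}$. For $c=0$ this is analytic elliptic regularity, and for $c>0$ it is Zerner's
theorem on non-characteristic boundaries (see \cite[Theorem~11.3.3]{KSa} for systems).
By Baire's theorem, the neighbourhood of a given point can be chosen independently of the element of~${\cal E}$.
As $S$ preserves ${\cal E}$ and acts cocompactly on $\{\rho=c\}$, we can take balls of a fixed radius for an invariant Riemannian metric.
After shrinking the radius, the local extensions agree on overlaps by the identity theorem.
This contradicts the choice of~$c$. So all elements extend to~$\Xi$. The extensions satisfy the relations of $M$ by the identity theorem,
and hence lie in~$M^\vee$.\Punkt

\appendix
\section{Proofs of the lemmas in Section~\ref{secprel}}\label{app}
{\bf Proof of Lemma~\ref{exh}.}
We write $\langle\cdot,\cdot\rangle$ for the Killing form of~$\cs$, and identify the tangent space of $\Xi$ at $go$ with $\cp_\C$ by means of~$g$.
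Let ${\rm pr}\colon\Xi\to S/K$ be the map $s\exp(iH)o\mapsto so$. Define
\begin{equation}\label{rho}
\rho(s\exp(iH)o):=|H|^2-\tr\log\cos(\ad_\cs H)
\end{equation}
and $\beta:=\beta_0\circ{\rm pr}$, where $\beta_0:=(1+{\rm dist}(\cdot,x_1)^2)^{1/2}$ for some $x_1\in S/K$.
We estimate the Hessians on a set $\{\rho\leq s\}$, with constants that depend on $s$ but not on~$x_1$. By equivariance, it suffices
to consider the points $\exp(iH)o$. Put $A:=\ad H$. For a tangent vector $Z=Z_1+iZ_2$ with $Z_1,Z_2\in\cp$, put
\[
\eta:=|[H,Z_1]|+|Z_2|.
\]
Step 1. \emph{The Hessian of $\rho$.} Let $\ca\sub\cp$ be maximal abelian with $H\in\ca$, and suppose first that $H$ is regular.
Let $H'\in\ca$ be the gradient at $H$ of the right hand side of~(\ref{rho}). On~$\ca$, this function is the sum of $|H|^2$ and a convex, Weyl group invariant
function. Hence $\alpha(H')/\alpha(H)\geq2$ for each root~$\alpha$. Also,
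\begin{equation}\label{drho}
d\rho(Z)=\langle H',Z_2\rangle .
\end{equation}
At our point, the vector field $W^*$ generated by $W\in\cs$ has the value $(e^{-iA}W)_{\cp_\C}$, and
$\nabla_ZW^*=[(e^{-iA}W)_{\ck_\C},Z]$. Differentiating $d\rho(W^*)=0$, we get $\Hess\rho(W^*,Z)=-d\rho(\nabla_ZW^*)$.
Take $W\in\cp$ and $W\in\ck$, respectively. This gives
\[
\Hess\rho(V,Z)=\langle[H',\tan(A)V],Z_1\rangle,\qquad
\Hess\rho(iV',Z)=\langle[H',\cot(A)V'],Z_2\rangle
\]
for $V\in\cp$ and $V'\in\cp\cap\ca^\perp$. On $i\ca$ we have the Euclidean Hessian, as $\exp(i\ca)o$ is flat and totally geodesic.
In terms of the root decomposition $\cp=\ca\oplus\bigoplus_{\alpha>0}\cp_\alpha$, we find that
\[
\Hess\rho(Z,Z)\geq2|Z_{2,\ca}|^2+2\sum_{\alpha>0}\alpha(H)\big(\tan\alpha(H)\,|Z_{1,\alpha}|^2+\cot\alpha(H)\,|Z_{2,\alpha}|^2\big).
\]
Thus
\begin{equation}\label{hrho}
\Hess\rho(Z,Z)\geq c\,\eta^2
\end{equation}
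for some $c>0$. By continuity, (\ref{drho}) and (\ref{hrho}) also hold for singular~$H$.\\[2.4mm]
Step 2. \emph{The Hessian of $\beta$.} Write $e^{iA}Z=Z_1+W$. Then $W\in\cs_\C$ is $O(\eta)$, and the geodesic with velocity $Z$ is
\[
\gamma(t)=\exp(t(Z_1+W))\exp(iH)o=\exp(tZ_1)\exp\big(tW-\tfrac{t^2}2[Z_1,W]+O(t^3)\big)\exp(iH)o .
\]
For small $V\in\cs_\C$, define $\Psi(V)\in\cp$ by ${\rm pr}(\exp(V)\exp(iH)o)=\exp(\Psi(V))o$. Since ${\rm pr}$ is equivariant and its fibre
is tangent to~$i\cp$, we have $d\,{\rm pr}(Z)=\cos(A)^{-1}Z_1=:Z_0$. So the differential of $\Psi$ at $0$ is
$\Psi'V=\cos(A)^{-1}\Rea(e^{-iA}V)_{\cp_\C}$. Using $[\cp,\cp]\sub\ck$, we obtain
\[
{\rm pr}\,\gamma(t)=\exp\big(tZ_0+\tfrac{t^2}2v+O(t^3)\big)o,\qquad v:=\Psi''(W,W)-\Psi'[Z_1,W].
\]
Now $Z_0=Z_1+O(\eta)$, and $\ad Z_1$ commutes with $e^{-iA}$ and with $\cos(A)^{-1}$ up to $O(\eta)$. Hence
\[
v=-[Z_0,W_1]+O(\eta^2),\qquad\mbox{where}\quad W_1:=\cos(A)^{-1}\Rea(e^{-iA}W)_{\ck_\C}=O(\eta).
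\]
Let $\xi\in\cp$ be the gradient of $\beta_0$ at~$o$, so that $|\xi|<1$, and put $H_1:=\beta_0(o)\xi$. The Hessian of
$\frac12{\rm dist}(\cdot,x_1)^2$ at $o$ is $\ad H_1\coth\ad H_1$. Therefore
\[
\Hess\beta_0=\beta_0(o)^{-1}\big(\ad H_1\coth\ad H_1-\xi\otimes\xi\big).
\]
This form is positive definite, and it dominates a fixed positive multiple of $|[\xi,\cdot\,]|^2$. Since
$|\langle\xi,v\rangle|\leq C\eta\,|[\xi,Z_0]|+C\eta^2$, we conclude that
\begin{equation}\label{hbeta}
\Hess\beta(Z,Z)=\Hess\beta_0(Z_0,Z_0)+\langle\xi,v\rangle\geq\tfrac12\Hess\beta_0(Z_0,Z_0)-C'\eta^2 .
\end{equation}
Step 3. \emph{The function $\phi$.} If $\eta=0$ and $Z_0=0$, then $Z=0$. By (\ref{hrho}) and (\ref{hbeta}), there is therefore a smooth, decreasing
function $\ve\colon\R\to\,]0,\infty[$ such that
\[
f_s(\zeta,x):=\rho(x)+\ve(s)\big(\beta(x)+|\zeta|^2\big)
\]
has a positive definite Hessian on $\cz_\C\times\{\rho\leq s\}$, for each~$s$.
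At a given point, $f_s-s$ has $s$-derivative at most~$-1$. Let $\phi$ be its unique zero.
Then $\phi$ is smooth and positive, and $f_s-s$ is a positive smooth multiple of $\phi-s$.
So $\{\phi\leq s\}=\{f_s\leq s\}$ is compact, and $\Hess\phi$ is positive definite on $\ker d\phi$.
In particular, all critical points are non-degenerate minima. As $X$ is connected, Morse theory shows that there is just one.
Finally, the normal charts are holomorphic, so $f_s$ is strictly plurisubharmonic on~$\Omega_s$. Then $-\log(s-f_s)$ is a strictly
plurisubharmonic exhaustion, and $\Omega_s$ is Stein.\Punkt\\[3mm]
{\bf Proof of Lemma~\ref{major}.}
For a formal series $v$ and $0<\theta<t$, put
\[
c_j(v):=\max\{\theta^{|\alpha|}|\partial^\alpha v_l(0)|/|\alpha|!\colon|\alpha|\leq j,\;l\leq r\}.
\]
The series converges on $D$ if and only if $\sup_jc_j(v)<\infty$ for every $\theta<t$. One direction follows from the multinomial theorem.
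The other follows from Stirling's formula and Cauchy's estimates on polydiscs with radii proportional to~$\alpha$.

For $\kappa\leq\gamma$, we have $\partial^\gamma(w^\kappa\partial^\beta v_l)(0)=\frac{\gamma!}{(\gamma-\kappa)!}\,\partial^{\gamma-\kappa+\beta}v_l(0)$.
With $k:=|\gamma|+|\beta|$, the first factor is at most $k!/(k-|\kappa|)!$. Hence
\[
|\partial^\gamma(b\,\partial^\beta v_l)(0)|\leq\|b\|\,k!\,\theta^{-k}c_k(v).
\]
Apply $\partial^\gamma$ to (\ref{riq}), and put $j:=|\gamma|+|\alpha_i|\geq1$. We get
\[
\theta^j|\partial^{\gamma+\alpha_i}v_{l_i}(0)|/j!\leq C+\big(\tfrac12+\tfrac Cj\big)c_j(v),
\]
with $C$ independent of~$\gamma$. All other derivatives of $v$ at $0$ are those of an element of $\cO(D)^r$. So they obey the same bound,
after increasing~$C$. For large~$j$, it follows that $c_j(v)\leq\max\{c_{j-1}(v),4C\}$. Thus $\sup_jc_j(v)<\infty$.\Punkt\\[3mm]
{\bf Proof of Lemma~\ref{cconv}.}
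Let $L=\Theta(L_0)$, and let $\wt L:=\{(1+\ve w_1,w)\colon w\in L_0\}$, a compact convex subset of $\C^{n+1}$.
Identify affine functions $\lambda$ on $\C^n$ with linear forms on~$\C^{n+1}$. Then $\lambda$ has no zero in $L$ if and only if the convex set
$\lambda(\wt L)$ misses~$0$. This means that a multiple of $\lambda$ has positive real part on~$\wt L$.

For a vector space $W$ of affine functions, let $W_L$ be the set of lines $\C\lambda\sub W$ such that $\lambda$ has no zero in~$L$.
It is the image of the open convex set $\{\lambda\in W\colon\Rea\lambda>0\mbox{ on }\wt L\}$ under a map with convex fibres and local sections.
A partition of unity gives a global section. So $W_L$ is a retract of a convex set, and hence is empty or contractible.

(a) Take for $W$ the affine functions which vanish at~$z$. The complex line through $(1,z)$ misses~$\wt L$, so $W_L\neq\emptyset$ by the Hahn--Banach theorem.

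(b) Take $W=\C\ell+\C1$. Then $W_L$ is the complement of $\ell(L)$ in the Riemann sphere. Thus $\ell(L)$ is a compact, connected set with
connected complement. If it is a point, use discs. Otherwise use the domains bounded by the level curves of a Riemann map of the complement.\Punkt

\end{document}
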